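\documentclass[letterpaper,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ddb}{\partial\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}

\title[Positive Webster curvature on boundaries of Stein domains]{On positive Webster curvature on the boundaries of Stein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The scattering operators of an ACHE metric of Bergman type are known to be positive when the boundary has positive Webster curvature. We show that this hypothesis puts no restriction on the topology of a Stein domain. Every strictly pseudoconvex domain in a Stein manifold can be shrunk, through strictly pseudoconvex domains, until its Fefferman contact form has positive Webster Ricci curvature and its CR Yamabe constant exceeds a positive dimensional constant. This follows from a surgery theorem for Stein handles of every index, parallel to the theorems of Gromov--Lawson, Schoen--Yau and Ammann--Dahl--Humbert in the real case. In particular, a closed contact three-manifold is Stein fillable if and only if it carries a CR structure with positive CR Yamabe constant and nonnegative CR Paneitz operator.
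\end{abstract}

\maketitle

\section{Introduction}

Positivity of the Webster curvature is a standing hypothesis in much of the analysis on strictly pseudoconvex domains. It controls the spectrum \cite{LW} and the scattering operators \cite{Wa} of \textit{asymptotically complex hyperbolic Einstein} (ACHE) metrics. In dimension three it enters the embedding theorem of \cite{CCY} and the positive mass theorem of \cite{CMY}. Here we ask to which domains, and to which contact manifolds, such theorems can apply. We show that every Stein domain can be deformed until the hypothesis holds.

We begin with the real case. If the conformal infinity of a Poincar\'e--Einstein manifold has positive Yamabe constant, then there is no $L^2$-eigenvalue \cite{Le1} and the renormalised scattering operators of order less than two are positive \cite{GQ}. This hypothesis restricts the topology of both the interior \cite{WY} and the boundary. For instance, no closed aspherical three-manifold has positive scalar curvature \cite{GL2}. The main source of examples is the following theorem \cite{GL1} \cite{SY} \cite{ADH}, in which $\sigma(M)$ is the supremum of the Yamabe constants of all conformal classes on $M$.

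\begin{theorem}[Gromov--Lawson, Schoen--Yau, Ammann--Dahl--Humbert]\label{thm.real}
Let $M'$ be obtained from a closed manifold $M$ by a surgery of codimension at least three. If $M$ has a metric of positive scalar curvature, then so does $M'$. Moreover $\sigma(M')\geq\min\{\sigma(M),\Lambda\}$, where $\Lambda>0$ depends only on the dimension.
\end{theorem}

\vspace{0.1in}

Now let $X$ be a complex manifold of complex dimension $n+1\geq2$ with a smooth positive volume form $\mu$, and let $M=\{\rho=0\}$ be a strictly pseudoconvex hypersurface. In holomorphic coordinates, let $m$ be the density of $\mu$ and put
$$
J[\rho]=-\det\begin{bmatrix}\rho&\rho_{\bar j}\\ \rho_i&\rho_{i\bar j}\end{bmatrix},\qquad
\theta_\rho=\frac{i}{2}(\overline\partial\rho-\partial\rho)\big|_M,\qquad
\theta_\mu=\Big(\frac{J[\rho]}{m}\Big)^{-\frac1{n+2}}\theta_\rho .
$$
The \textit{Fefferman contact form} $\theta_\mu$ depends only on $M$ and $\mu$.

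Suppose that $\Omega\subset\C^{n+1}$ is a smooth bounded strictly pseudoconvex domain and $\mu$ is Euclidean. Then $\theta_\mu$ is the contact form induced by the Cheng--Yau solution \cite{CY} of $J[\rho]=1$, and $-\frac i2\ddb\log(-\rho)$ is the K\"ahler form of the ACHE metric $g$ of $\Omega$. Following Li \cite{Li}, we call $\Omega$ \textit{strictly super-pseudoconvex} if $\theta_\mu$ has positive Webster scalar curvature. Write $\triangle_g=\frac14\delta d$ and let $P_{2\gamma}$ be the renormalised scattering operators of $g$, as in \cite{Wa}. The following is proved in \cite{LW} and \cite{Wa}.

\begin{theorem}[Li--Wang, F. Wang]\label{thm.known}
If $\Omega$ is strictly super-pseudoconvex, then the Cheng--Yau solution is plurisubharmonic and the spectrum of $\triangle_g$ is $[(n+1)^2/4,\infty)$. For $\gamma\in(0,1)$, the operator $P_{2\gamma}$ has positive spectrum and satisfies the maximum principle, and $Q_{2\gamma}=P_{2\gamma}1>0$.
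\end{theorem}

Much less is known about the existence of such structures than in the real case. Positivity of the CR Yamabe constant $Y$ is preserved by connected sums. This is due to W. Wang \cite{WW} and Cheng--Chiu \cite{CC} in the spherical case, and to Cheng--Chiu--Ho \cite{CCH} in dimension three; Dietrich \cite{Di} obtained a Kobayashi-type inequality. These results concern handles of index one, and they do not assert that the new structure is embeddable. For toric contact manifolds see \cite{LST}. We know of no earlier surgery theorem for handles of higher index.

Our first result is an existence theorem. A \textit{Stein cobordism} from $M_-$ to $M_+$ is a compact region $W\subset X$ with $\partial W=M_-\sqcup M_+$, carrying a smooth strictly plurisubharmonic function for which $M_-$ and $M_+$ are the regular minimal and maximal level sets. We allow $M_-=\emptyset$. If the function has no critical points we call $W$ a \textit{pseudoconvex collar}. In that case $M_-$ and $M_+$ are contactomorphic by Gray's theorem.

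\begin{theorem}\label{thm.1}
For each $n\geq1$ there is a constant $c_n>0$ with the following property. Let $\Omega\Subset X$ be a smooth strictly pseudoconvex domain in a Stein manifold of dimension $n+1$, and let $\mu$ be any smooth positive volume form on $X$. Then there is a strictly pseudoconvex domain $\Omega'\Subset\Omega$ such that
\begin{itemize}
\item[(a)] $\overline\Omega\setminus\Omega'$ is a pseudoconvex collar;
\item[(b)] $\theta_\mu$ has positive definite Webster Ricci curvature on $\partial\Omega'$;
\item[(c)] $Y(\partial\Omega')\geq c_n$.
\end{itemize}
\end{theorem}

It is a special case of our second result, which is parallel to Theorem \ref{thm.real}. We put $Y(\emptyset)=+\infty$.

\begin{theorem}\label{thm.2}
For each $n\geq1$ there is a constant $\Lambda_n>0$ with the following property. Let $W$ be a Stein cobordism from $M_-$ to $M_+$ in a complex manifold of dimension $n+1$ with volume form $\mu$. Assume that $\theta_\mu$ has positive Webster scalar (respectively Ricci) curvature on $M_-$. Then for every $\varepsilon>0$ there is a pseudoconvex collar in $W$, from a hypersurface $M'$ to $M_+$, such that
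\begin{itemize}
\item[(a)] $\theta_\mu$ has positive Webster scalar (respectively Ricci) curvature on $M'$;
\item[(b)] $Y(M')\geq\min\{Y(M_-),\Lambda_n\}-\varepsilon$.
\end{itemize}
\end{theorem}

Every positive contact form on $M_-$ equals $\theta_\mu$ for some $\mu$, so the scalar version applies whenever $Y(M_-)>0$. There is no restriction on the handles; Legendrian surgery is allowed, even on three-manifolds. To see why this is compatible with Theorem \ref{thm.real}, count the Reeb direction twice. An isotropic $k$-sphere then has codimension $2n+2-k\geq n+2\geq3$.

\begin{corollary}\label{cor.1}
\begin{itemize}
\item[(a)] Every Stein fillable contact manifold of dimension $2n+1$ carries an embeddable CR structure with $Y\geq c_n$ and with a contact form of positive Webster Ricci curvature.
\item[(b)] A closed connected cooriented contact three-manifold is Stein fillable if and only if it carries a CR structure with $Y>0$ and nonnegative CR Paneitz operator.
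\end{itemize}
\end{corollary}

Part (b) is a converse, at the level of contact structures, to the embedding theorem of Chanillo--Chiu--Yang. It applies to the links of all normal surface singularities, including the aspherical ones. Part (a) bounds the contact Yamabe invariant studied in \cite{Di} from below by $c_n$. For the circle bundles over surfaces of positive genus considered there, the lower bound in \cite{Di} is nonpositive.

\begin{corollary}\label{cor.2}
\begin{itemize}
\item[(a)] Every smooth bounded strictly pseudoconvex domain in $\C^{n+1}$ is isotopic, through strictly pseudoconvex subdomains, to a strictly super-pseudoconvex domain. All the conclusions of Theorem \ref{thm.known} hold on the latter.
\item[(b)] For $n\geq2$, a smooth bounded domain in $\C^{n+1}$ is isotopic to a strictly super-pseudoconvex one if and only if its closure has a handle decomposition without handles of index greater than $n+1$.
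\end{itemize}
\end{corollary}

The strategy of surrounding the stable discs of a plurisubharmonic Morse function by thin pseudoconvex handles is Eliashberg's \cite{El} \cite{CE}; see also \cite{FK}. Slow bending goes back to \cite{GL1}, and for hypersurfaces to Lawson--Michelsohn \cite{LM}. The difficulty here is that the Webster curvature involves four derivatives of the hypersurface. We take the handle in the form $\{q<f(w)\}$, where $q$ is comparable to the squared distance to the disc, $w$ is holomorphic, and $f$ is a function on the plane. The role of $w$ is that of a local Lefschetz fibration, cf.\ \cite{GP}. The key computation is that a family of cones joining the Heisenberg group to a tube has positive curvature.

Section 2 fixes the setting and constructs $q$ and $w$. Section 3 constructs the handle and proves that it is pseudoconvex and positively curved. Section 4 estimates the CR Yamabe constant and completes the proofs.

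\vspace{0.2in}
\section{Geometric Setting}

\subsection{Webster curvature.}
Let $M=\{\rho=0\}$ be strictly pseudoconvex as the boundary of $\{\rho<0\}$, and let $\{Z_\alpha\}$ be a frame of $\cH=T_{1,0}X\cap\C TM$. We regard $\ddb\psi$ as the Hermitian form $[\psi_{i\bar j}]$. The Levi form of $\theta_\rho$ is $h=\ddb\rho|_\cH$. The $(1,0)$-vector field $\Xi$ and the transverse curvature $r$ are defined by
$$
\partial\rho(\Xi)=1,\qquad \Xi\,\lrcorner\,\ddb\rho=r\,\overline\partial\rho,
$$
and $N=\Xi+\overline\Xi$. Greek indices denote Tanaka--Webster covariant derivatives. For real $\psi$ we write $|\partial_b\psi|^2=\psi_\alpha\psi^\alpha$ and $\triangle_b\psi=-(\psi_\alpha{}^\alpha+\psi_{\bar\alpha}{}^{\bar\alpha})$. For $\theta_\rho$ one has, by \cite{LL} and \cite{GrL},
\begin{align}
R_{\alpha\bar\beta}&=-\ddb\log J[\rho](Z_\alpha,Z_{\bar\beta})+(n+1)r\,h_{\alpha\bar\beta},\label{eq.ll}\\
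\psi_{\alpha\bar\beta}+\psi_{\bar\beta\alpha}&=2\,\ddb\psi(Z_\alpha,Z_{\bar\beta})-(N\psi)h_{\alpha\bar\beta}.\label{eq.hess}
\end{align}
If $\theta'=e^\psi\theta$, then by \cite{Le2}
\begin{align}
R'_{\alpha\bar\beta}&=R_{\alpha\bar\beta}-\tfrac{n+2}{2}(\psi_{\alpha\bar\beta}+\psi_{\bar\beta\alpha})+\big(\tfrac12\triangle_b\psi-(n+1)|\partial_b\psi|^2\big)h_{\alpha\bar\beta},\label{eq.ric}\\
e^\psi R_{\theta'}&=R_\theta+(n+1)\triangle_b\psi-n(n+1)|\partial_b\psi|^2.\label{eq.scal}
\end{align}
Put $L=\log(J[\rho]/m)$. Substituting $\psi=-L/(n+2)$ into (\ref{eq.ll})--(\ref{eq.ric}) gives
\begin{equation}\label{eq.S}
\begin{gathered}
\Ric_{\theta_\mu}=-\ddb\log m|_\cH+(n+1)S\,h,\\
S=r+\frac{\mathrm{tr}_h(\ddb L|_\cH)}{(n+1)(n+2)}-\frac{NL}{n+2}-\frac{|\partial_bL|^2}{(n+2)^2}.
\end{gathered}
\end{equation}
For $m=1$ this is the formula used in \cite{Li} \cite{LS}.

Thus $\Ric_{\theta_\mu}$ at a point is a smooth function of the $4$-jet of $\rho$ and the $2$-jet of $\log m$. It is invariant under biholomorphisms and under multiplication of $\mu$ by a constant. From now on we call $M$ \textit{positive} if $R_{\theta_\mu}>0$ or if $\Ric_{\theta_\mu}>0$, according to the version of Theorem \ref{thm.2} being proved. Both conditions are open.

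\subsection{CR Yamabe constant.}
Let $p=2+\frac2n$ and $dV_\theta=\theta\wedge(d\theta)^n$. For compact $M$ and real $U$, put as in \cite{JL}
$$
\cE_\theta(U)=\int_M\big(2p|\partial_bU|^2+R_\theta U^2\big)dV_\theta,\qquad
Y(M)=\inf_{U\neq0}\frac{\cE_\theta(U)}{\|U\|^2_{p}} .
$$
Both $\cE_\theta(U)$ and $\|U\|_p$ are unchanged when $(\theta,U)$ is replaced by $(e^\psi\theta,e^{-n\psi/2}U)$.

If $M$ is positive and $M_j\to M$ smoothly, then $Y(M_j)\to Y(M)$. Indeed, Gray's theorem identifies the contact structures, and then the energies and the norms differ by factors tending to $1$.

\subsection{Elementary cobordisms.}
Until the final proofs in Section \ref{sec.end} we make two assumptions.
\begin{itemize}
\item[\textbf{(A1)}] $W=\{a\leq\varphi\leq b\}$ is a Stein cobordism and $\varphi$ is real analytic and strictly plurisubharmonic near $W$. It has exactly one critical point $o$, which is nondegenerate of index $\ell$, and $a<0<\varphi(o)<b$.
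\item[\textbf{(A2)}] The hypersurface $M=\{\varphi=0\}$, which may be empty, is positive.
\end{itemize}

The next lemma turns a weakly increasing family of domains into a collar.

\begin{lemma}\label{lem.collar}
Let $\rho_t$, $0\leq t\leq b$, be a smooth family of functions on $W$. Suppose that $\rho_t<0$ on $\{\varphi=a\}$, and that $\rho_t=\varphi-t$ near $\{\varphi=b\}$ and also for all $t$ near $b$. Suppose that each $\{\rho_t=0\}$ is a regular strictly pseudoconvex level set on which $\partial_t\rho_t\leq0$.

Then there are hypersurfaces $\Sigma'$, arbitrarily $C^\infty$-close to $\{\rho_0=0\}$, with the following property. The region between $\Sigma'$ and $\{\varphi=b\}$ carries a function $\varphi'$ without critical points and with strictly pseudoconvex level sets, which vanishes on $\Sigma'$ and equals $\varphi$ near $\{\varphi=b\}$.
\end{lemma}

\begin{proof}
Since $0$ is a regular value, $\partial_t\rho_t\leq C|\rho_t|$ for some $C>0$. Choose a cut-off $\zeta(t)$ that vanishes near $b$ and equals $1$ except on an interval where $\rho_t=\varphi-t$. Put
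$$
\rho'_t=\rho_t+\varepsilon\zeta(t)e^{-2Ct}.
$$
For small $\varepsilon>0$ the zero sets are still regular and strictly pseudoconvex. On them $\partial_t\rho'_t\leq-C\varepsilon e^{-2Ct}$ where $\zeta=1$, and $\partial_t\rho_t'=-1+O(\varepsilon)$ elsewhere. As $\rho_b'\leq0$, for each $x$ with $\rho'_0(x)\geq0$ the function $t\mapsto\rho'_t(x)$ has exactly one zero $\varphi'(x)$. The implicit function theorem gives the remaining assertions.
\end{proof}

\subsection{The stable disc.}
Let $D\subset W$ be the stable manifold of $o$ for the gradient of $\varphi$ in the K\"ahler metric $\ddb\varphi$. It is a compact real analytic disc of dimension $\ell$ with boundary in $\{\varphi=a\}$. It is isotropic \cite[Chapter 2]{CE}, so $TD\perp iTD$ and $\ell\leq n+1$. The gradient is tangent to $D$, so $d\varphi$ vanishes on $(TD)^\perp$.

We call holomorphic coordinates $(z',z'')\in\C^\ell\times\C^{n+1-\ell}$, with $z'=x'+iy'$, \textit{adapted} if $D=\{y'=0,\ z''=0\}$ and the $z''$-directions are orthogonal to the $z'$-directions along $D$. They exist near each point of $D$: extend holomorphically a real analytic parametrisation of $D$ and a real analytic frame of $(TD\oplus iTD)^\perp$. We write $|\cdot|_{x'}$ for the norm of $\ddb\varphi$ at $(x',0)$, and $O_3$ for a smooth function vanishing to third order along $D$.

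\begin{lemma}\label{lem.w}
There is a holomorphic function $w=u+iv$ near $D$, equal to $-\varphi$ on $D$, such that $q=\varphi+u$ and $w$ have the following form in any adapted coordinates:
\begin{equation}\label{eq.normal}
q=2|y'|^2_{x'}+|z''|_{x'}^2+O_3,\qquad w=w_0(z')-\cB_{z'}(z'',z'')+O(|z''|^3).
\end{equation}
Here $w_0$ is the holomorphic extension of $-\varphi|_D$ and $\cB_{z'}$ is complex bilinear.
\end{lemma}

\begin{proof}
In adapted coordinates $\varphi+\re w_0$ vanishes to second order along $D$. Its quadratic part is
$$
\alpha(y',y')+\re\beta(y',z'')+\gamma(z'',\bar z'')+\re\cB(z'',z''),
$$
with coefficients real analytic in $x'$. Its complex Hessian along $D$ is $\ddb\varphi$. This forces $\alpha(y',y')=2|y'|^2_{x'}$, $\gamma(z'',\bar z'')=|z''|^2_{x'}$ and, by orthogonality, $\beta=0$. Extending $\cB$ holomorphically in $z'$ gives a local solution $w=w_0-\cB$.

The Hessian of $q$ along $D$ prescribed by (\ref{eq.normal}) does not depend on the coordinates. So the difference of two local solutions vanishes on $D$ and has real part $O_3$. Its Taylor coefficients in $z''$ of order at most two then vanish on $D$, and hence on the complexification $\{z''=0\}$ of $D$. If $\mathcal I$ is the ideal sheaf of the complexification, the local solutions therefore define a section of $\mathcal O/\mathcal I^3$ near $D$. The compact totally real disc $D$ has a basis of Stein neighbourhoods \cite{HW}, and Cartan's Theorem B lifts this section to a holomorphic function.
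\end{proof}

Fix a small neighbourhood $\cU$ of $D$ in $W$. We may assume that on $\overline\cU$ the function $q$ is comparable to $\mathrm{dist}(\cdot,D)^2$, and that
\begin{equation}\label{eq.U}
\varphi=q-u,\qquad v^2\leq Cq,\qquad -u\leq\varphi\leq b_1\quad\text{for some } b_1<b.
\end{equation}
On $\C^n$ or $\C^{n+1}$ we write
$$
Q_k(z)=|z|^2-\re\sum_{j\leq k}z_j^2=2\sum_{j\leq k}(\im z_j)^2+\sum_{j>k}|z_j|^2 .
$$

Suppose $\ell\geq1$ and put $k=\ell-1$. Near any point of $D\setminus\{o\}$ we can use $w$ as one of the coordinates $z'$, and by (\ref{eq.normal}) the coordinates remain adapted. We then write them as $(z,w)\in\C^n\times\C$. Cover $D\cap M$ by finitely many such charts.

Let $x$ be close to $D\cap M$ and let $u_0\in\R$ be small. Make a real affine change of $(z_1,\dots,z_k)$ and a complex linear change of $(z_{k+1},\dots,z_n)$ in one of these charts, so that
$$
\re z_j(x)=0\quad(j\leq k),\qquad q(z,u_0)=Q_k(z)+O(|z|^3).
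$$
We call the result a \textit{chart for} $(x,u_0)$. These changes and their inverses are uniformly bounded. Hence $|z(x)|^2\leq Cq(x)$ and, for small $0<s'\leq s$,
\begin{equation}\label{eq.scale}
s^{-2}q(s\tilde z,\,u_0+s'\tilde w)=Q_k(\tilde z)+O(s+s'/s)
\end{equation}
in every $C^j$ norm on bounded sets, uniformly in the chart.

\vspace{0.2in}
\section{Handles of Positive Curvature}

\subsection{Preliminary Computation}
The handle will be modelled on two kinds of hypersurfaces in $\C^{n+1}$.

\begin{lemma}\label{lem.model}
Let $\mu$ be the Euclidean volume form.
\begin{itemize}
\item[(a)] For $0\leq\ell\leq n+1$, the tube defined by $\rho=Q_\ell-1$ satisfies $\Ric_{\theta_\mu}\geq\frac13h$.
\item[(b)] For $0\leq k\leq n$ and $0<\sigma<1$, the cone defined in $\{w\neq0\}$ by $\rho=Q_k(z)-u+\sigma|w|$ satisfies $\Ric_{\theta_\mu}\geq\frac{2\sigma}{3|w|}h$.
\end{itemize}
\end{lemma}

\begin{proof}
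In both cases there are local holomorphic coordinates in which
$$
\rho=|\zeta|^2-\re\sum a_j\zeta_j^2-\text{const},\qquad a_j\geq0 .
$$
In (b) take $\zeta=(z,\sqrt{\sigma w})$, so that $a_{n+1}=1/\sigma$. We measure norms in the flat metric $\ddb\rho$ and put $F=|\partial\rho|^2-\rho$. Then $J[\rho]=F\det[\rho_{i\bar j}]$ in any coordinates, and $r=|\Xi|^2=1/F$ on $\{\rho=0\}$. In the coordinates $\zeta$,
$$
F=\sum\big(a_j^2|\zeta_j|^2-a_j\re\zeta_j^2\big)+\text{const},\qquad
F_j=-a_j\overline{\rho_j},\qquad F_{i\bar j}=a_j^2\delta_{ij}.
$$
By the Cauchy--Schwarz inequality, $|\partial F(V)|^2\leq|\partial\rho|^2\,\ddb F(V,\overline V)$. Hence $\ddb\log F\geq0$ at the points of $\{\rho=0\}$.

We claim that on $\{\rho=0\}$
\begin{equation}\label{eq.claim}
\ddb L\geq0,\qquad|\partial L|^2\leq r .
\end{equation}
In (a) we have $L=\log F$ and $a_j\leq1$. So $|\partial F|^2\leq|\partial\rho|^2=F$, and the claim follows.

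In (b) we have $L=\log F-\log|w|+\text{const}$, which gives the first inequality. Put $Q'=2\sum_{j\leq k}(\im z_j)^2$. Then
$$
F=Q'+\frac{|w|}{\sigma}-u,\qquad F\,\partial L=\partial Q'-\frac{Q'+iv}{2w}\,dw .
$$
Since $|\partial Q'|^2=2Q'$ and $|dw|^2=4|w|/\sigma$, we obtain
$$
\sigma|w|\big(F-F^2|\partial L|^2\big)=u^2-Q'^2-\sigma|w|(u+Q')=(u+Q')(u-\sigma|w|-Q').
$$
On the cone $u-\sigma|w|=Q_k\geq Q'\geq 0$, so this is nonnegative. This proves (\ref{eq.claim}).

Write $|\Xi L|=\xi r$. As $\Xi\perp\cH$, (\ref{eq.claim}) gives $0\leq\xi\leq1$ and $|\partial_bL|^2\leq(1-\xi^2)r\leq2(1-\xi)r$. By (\ref{eq.S}),
$$
S\geq r\Big(1-\frac{2\xi}{n+2}-\frac{2(1-\xi)}{(n+2)^2}\Big)\geq\frac{n}{n+2}\,r .
$$
Thus $\Ric_{\theta_\mu}\geq\frac23rh$. Finally $F\leq2$ on the tube and $F\leq|w|/\sigma$ on the cone.
\end{proof}

For $\sigma=0$ the function in (b) has constant $J[\rho]$ and $r=0$, so all its level sets have $\Ric_{\theta_\mu}=0$. As $\sigma\to1$ the cone becomes thin and looks locally like a tube.

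\subsection{Shape Functions}
We use five parameters, chosen in the order
$$
\tau\geq100\ \text{ large},\qquad \kappa,\ \delta,\ \lambda,\ \eta>0\ \text{ small}.
$$
A constant is \textit{universal} if it depends only on $n$. The parameters $\tau$ and $\kappa$ will be universal. The constants in $O(\cdot)$ may depend on $\tau$ and on $(W,\varphi,\mu)$, but not on $\delta,\lambda,\eta$. Fix a smooth nonincreasing function $\chi$ on $\R$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Put $\sigma_1=\tau/(1+\tau)$. Fix a smooth positive nonincreasing function $\Theta$ with $\Theta(x)=\sigma_1$ for $x\leq0$ and $\Theta(x)=e^{-x}$ for $x\geq1$. Define
$$
\sigma(\varrho)=\chi(\varrho/\delta)\,\Theta\Big(\kappa\log\frac{\varrho}{5\lambda}\Big),\qquad\varrho>0 .
$$
Then $\sigma=\sigma_1$ for $\varrho\leq5\lambda$, $\sigma=0$ for $\varrho\geq2\delta$, and
\begin{equation}\label{eq.slow}
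|(\varrho\partial_\varrho)^j\sigma|\leq C_j\kappa\sigma\qquad(\varrho\leq\delta,\ j\geq1),
\end{equation}
where $C_j$ depends only on $j$ and $\Theta$. As $\lambda\to0$, $\sigma\to0$ smoothly on compact subsets of $(0,\infty)$.

Next let $A(u)$ be the smooth positive nondecreasing function given by
$$
A(u)=\chi(u/\eta)\eta^2+\big(1-\chi(u/\eta)\big)u^2\quad(u\leq\tfrac12),\qquad A(u)=u\quad(u\geq1),
$$
with a fixed interpolation in between. We have
\begin{equation}\label{eq.A}
|A^{(j)}|\leq C_jA^{1-j/2}\qquad(j\geq1),
\end{equation}
with constants independent of $\eta$. For $w=u+iv\in\C$ put
$$
B(w)=\chi(u)+\big(1-\chi(u)\big)(|w|+u),\qquad
g(w)=\frac1{1+\tau}\Big(A(u)-\frac{\tau v^2}{B(w)}\Big).
$$
Since $v^2=(|w|+u)(|w|-u)$, we have $g=u-\sigma_1|w|$ for $u\geq2$.

Let $\Pi=\{u<3,\ |v|<1\}$, and define the \textit{shape function}
\begin{equation}\label{eq.f}
f(w)=\begin{cases}\lambda\,g(w/\lambda),&w\in\lambda\Pi,\\ u-\sigma(|w|)\,|w|,&w\notin\lambda\Pi.\end{cases}
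\end{equation}
The two expressions agree near the part of $\partial(\lambda\Pi)$ where $u>2\lambda$. On the rest of $\partial(\lambda\Pi)$ both are negative. We interpolate between them in a thin neighbourhood of that set, keeping $f$ negative there. Then $f$ is smooth on $\C$ and
\begin{equation}\label{eq.supp}
f>0\ \text{ on }\R,\qquad \mathrm{supp}(f-u)\subset\{u\leq2\delta,\ f\leq2\delta\}.
\end{equation}
The set $\{f>0\}$ is a half-plane with a thin spike along the negative real axis.

\begin{lemma}\label{lem.thin}
Let $w_*=u_*+iv_*\in\overline\Pi$ with $g(w_*)\geq0$. Put $A_*=A(u_*)$ and $d=(A_*B(u_*)/\tau)^{1/2}$. Then $|v_*|\leq3d$, and for large $\tau$
$$
\frac{1+\tau}{A_*}\,g(u_*+d\tilde w)=1-\tilde v^2+O(\tau^{-1/2})
$$
in every $C^j$ norm on $\{|\tilde w|\leq5\}$. Here the constants depend only on $j$.
\end{lemma}

\begin{proof}
On $\overline\Pi$ we have $1\leq B\leq7$, so $v_*^2\leq A_*B(w_*)/\tau\leq7d^2$. The left side of the formula equals
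$$
\frac{A(u_*+d\tilde u)}{A_*}-\tilde v^2\frac{B(u_*)}{B(u_*+d\tilde w)} .
$$
By (\ref{eq.A}), $\sqrt A$ is uniformly Lipschitz. Also $d\leq(7A_*/\tau)^{1/2}$. Hence the first quotient is $1+O(\tau^{-1/2})$, and by (\ref{eq.A}) its $j$-th derivative is $O(\tau^{-j/2})$. The same holds for the second quotient, because $A_*\leq3$ and the derivatives of $B$ are bounded near $\overline\Pi$.
\end{proof}

\begin{lemma}\label{lem.f}
Let $\tau$ be large and $\kappa$, $\lambda$ small. On $\{f\geq0\}$ we have
$$
0\leq f_u\leq1+o(1),\qquad|f_v|\leq1,\qquad vf_v\leq o(1)v^2,\qquad f_{uu}+f_{vv}\leq o(1),
$$
where $o(1)\to0$ as $\lambda\to0$ with $\delta$ fixed, uniformly in $\eta$.
\end{lemma}

\begin{proof}
First let $w\in\lambda\Pi$. We have $g_u\geq0$ because $A'\geq0$ and $B_u\geq0$. By Lemma \ref{lem.thin}, $|\nabla g|\leq CA_*/(\tau d)\leq C\tau^{-1/2}$ and $g_{uu}+g_{vv}<0$. The same lemma shows that the even function $g(u_*+iv)$ is concave for $|v|\leq3d$. So $vg_v\leq0$.

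Outside $\lambda\Pi$ we have $u\geq0$ and $f=u-H(|w|)$ with $H(\varrho)=\varrho\sigma(\varrho)$. Thus
$$
f_u=1-H'\frac u{|w|},\qquad f_v=-H'\frac{v}{|w|},\qquad f_{uu}+f_{vv}=-H''-\frac{H'}{|w|}.
$$
For $\varrho\leq\delta$, (\ref{eq.slow}) and $\sigma'\leq0$ give $0\leq H'\leq\sigma_1$ and $H''+H'/\varrho\geq0$. For $\varrho\geq\delta$, $H\to0$ smoothly as $\lambda\to0$.
\end{proof}

\subsection{Pseudoconvexity}
We return to $W$, where $w$ is the function of Lemma \ref{lem.w}. For small $\delta$, the set
$$
K=\{x\in\cU:\ q\leq2\delta,\ u\leq2\delta\}
$$
is a compact subset of $\cU\cap\mathring W$ containing $o$. Take a cut-off $\chi_\cU$ with compact support in $\cU$ and values in $[0,1]$, equal to $1$ near $K$. For $0\leq t\leq b$ put
$$
\rho_t=\varphi-t-\chi_\cU\cdot\big(f(w+t)-u-t\big),\qquad\Sigma=\{\rho_0=0\}.
$$
The hypersurface $\Sigma$ is $M$ with the handle attached. As $t$ increases, the base of the handle slides up the disc and over the critical point.

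\begin{proposition}\label{prop.family}
For small $\delta$ and $\lambda$, the family $\rho_t$ satisfies the hypotheses of Lemma \ref{lem.collar}. In $\cU$, the functions $\rho_t$ and $q-f(w+t)$ have the same zeros and agree near them.
\end{proposition}

\begin{proof}
Near $K$ we have $\rho_t=q-f(w+t)$. Suppose that $x\in\cU\setminus K$ and $w(x)+t\in\mathrm{supp}(f-u)$. By (\ref{eq.supp}), $u+t\leq2\delta$ and $f(w+t)\leq2\delta$ at $x$. Then $u\leq 2\delta$, so $q>2\delta$. Hence $\varphi-t$, $q-f(w+t)$ and their convex combination $\rho_t$ are all positive at $x$. This proves the second assertion. It also shows that $\rho_t=\varphi-t$ near every zero outside $K$, and such a zero is not a critical point of $\varphi$.

By (\ref{eq.U}) and (\ref{eq.supp}), $\rho_t=\varphi-t$ near $\partial W$, and everywhere if $t>b_1+2\delta$.

It remains to consider a zero in $K$. There $f(w+t)=q\geq0$, so Lemma \ref{lem.f} applies. It gives $\partial_t\rho_t=-f_u\leq0$ and, for small $\lambda$,
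$$
\ddb\rho_t=\ddb\varphi-\tfrac14(f_{uu}+f_{vv})|dw|^2>0 .
$$
Moreover $q>0$ at this point, since on $D$ the function $w$ is real and so $f(w+t)>0$.

We now show that $d\rho_t\neq0$. There are $c>0$ and finitely many adapted charts covering $D$ in which, with the notation of (\ref{eq.normal}),
$$
d^2w_0(x')\geq0,\qquad|\cB_{x'}(z'',z'')|\leq(1-c)|z''|^2_{x'} .
$$
Away from $o$, take $w$ as a coordinate; then $w_0$ is linear and $\cB=0$. At $o$, the Hessian of $\varphi$ is negative definite on $T_oD$ and positive definite on its orthogonal complement. The quadratic part of $\varphi$ in the $z''$-directions is $|z''|^2+\re\cB(z'',z'')$, so both inequalities hold near $o$.

In such a chart let $E$ be the radial vector field in $y'$ plus one half of the radial vector field in $z''$. From (\ref{eq.normal}),
$$
u=w_0(x')-\tfrac12d^2w_0(y',y')-\re\cB+O_3,\qquad v=dw_0(y')-\im\cB+O_3 .
$$
Therefore
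$$
Eq\geq q-Cq^{3/2},\qquad Eu\leq(1-c)q+Cq^{3/2},\qquad|Ev-v|\leq Cq^{3/2}.
$$
Lemma \ref{lem.f} and $v^2\leq Cq$ now give
$$
E\rho_t=Eq-f_uEu-f_vEv\geq\big(c-C\sqrt\delta-o(1)\big)q>0. \qedhere
$$
\end{proof}

\subsection{Curvature}
In $\cU$ we use the defining function $\rho=q-f(w)$ of $\Sigma$. For $5\lambda<\delta_1\leq\delta$ put
$$
\cN(\delta_1)=\{x\in\Sigma\cap\cU:\ w\in\lambda\Pi\ \text{ or }\ |w|<\delta_1\}.
$$
Let $M_\lambda$ be the closed hypersurface defined in the same way as $\Sigma$, but with $f$ replaced by $u-(1-\chi(4|w|/\delta_1))\sigma(|w|)|w|$. For fixed $\delta$ and $\delta_1$,
\begin{equation}\label{eq.outer}
\Sigma=M_\lambda\ \text{ near }\ \Sigma\setminus\cN(\delta_1),\qquad M_\lambda\to M\ \text{ smoothly as }\lambda\to0 .
\end{equation}

\begin{proposition}\label{prop.curv}
There are universal $\tau$ and $\kappa$ such that $\Sigma$ is positive whenever $\delta,\lambda,\eta$ are successively chosen small enough.
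\end{proposition}

\begin{proof}
By (A2) and (\ref{eq.outer}) we need only consider $x\in\cN(\delta)$. In each of three cases we rescale a chart. We write $\tilde x$ for the coordinates of $x$ in the rescaled chart, and put $\tilde\rho=s^{-2}\rho$ for a suitable scale $s$. When $\ell=0$ only the first case occurs.

\smallskip
\textit{Case 1: $w(x)\in\lambda\Pi$ and $u(x)\leq-\lambda$.} Here
$$
\rho=q+\frac{\sigma_1}{\lambda}v^2-s^2,\qquad s^2=\frac{\lambda\eta^2}{1+\tau}.
$$
In an adapted chart, take as origin the point of $D$ with the same $x'$-coordinates as $x$. By (\ref{eq.normal}), the quadratic part of $q+\sigma_1v^2/\lambda$ at the origin is a positive definite form in $y'$ plus a positive definite Hermitian form in $z''$. A linear change, real in $z'$, turns it into $Q_\ell$. Now divide all coordinates by $s$. As $\eta\to0$ with $\lambda$ fixed, $\tilde\rho\to Q_\ell-1$ and $\log m-\log m(0)\to0$ smoothly on bounded sets, uniformly in $x$. Also $|\tilde x|\leq2$. Positivity follows from Lemma \ref{lem.model}(a).

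\smallskip
\textit{Case 2: $w(x)=\lambda w_*\in\lambda\Pi$ and $u(x)>-\lambda$.} We use the notation of Lemma \ref{lem.thin}. In a chart for $(x,\lambda u_*)$ put
$$
s^2=\frac{\lambda A_*}{1+\tau},\qquad z=s\tilde z,\qquad w=\lambda u_*+\lambda d\,\tilde w .
$$
Both $s$ and $\lambda d/s$ are $O(\sqrt\lambda)$. By (\ref{eq.scale}) and Lemma \ref{lem.thin},
$$
\tilde\rho=Q_k(\tilde z)+\tilde v^2-1+O(\tau^{-1/2})+O(\sqrt\lambda)
$$
with all derivatives, and the constants in the first error term are absolute. Also $\log m$ is constant up to $O(\sqrt\lambda)$. Since $q(x)\leq s^2$, the point $\tilde x$ satisfies $|\tilde z|\leq2$ and $|\tilde w|\leq3$. The hypersurface $Q_k(\tilde z)+\tilde v^2=1$ is linearly equivalent to the tube $Q_\ell=1$. So Lemma \ref{lem.model}(a) gives positivity for a large universal $\tau$ and small $\lambda$. We now fix $\tau$.

\smallskip
\textit{Case 3: $w(x)\notin\lambda\Pi$.} Put $s^2=|w(x)|<\delta$ and $\sigma_*=\sigma(s^2)$. The curvature of the model cone is only of size $\sigma_*$, which may be much smaller than $s$. We therefore need every error term to contain the factor $\sigma_*$.

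In a chart for $(x,0)$ put $z=s\tilde z$ and $w=s^2\tilde w$. Then
$$
\tilde\rho=q_s-\tilde u+\tilde H,\qquad q_s=s^{-2}q(s\tilde z,s^2\tilde w),\qquad\tilde H=\sigma(s^2|\tilde w|)\,|\tilde w| .
$$
The function $q_s$ and the density $m_s=m(s\tilde z,s^2\tilde w)$ extend smoothly to $s=0$, where $q_0=Q_k$ and $m_0$ is constant. At $\tilde x$ we have $|\tilde w|=1$ and $|\tilde z|\leq2$.

The function $Q_k-\tilde u+\sigma_*|\tilde w|$ is $O(s)$ at $\tilde x$, and its $\tilde u$-derivative is at most $\sigma_1-1<0$. So $\tilde x$ lies within $O(s)$ of a point $\tilde x_0$ of the cone with parameter $\sigma_*$. Let $\mathbf j$ be the collection of derivatives of orders $1$ to $4$ of $\tilde H$ at $\tilde x$. Let $\mathbf j_0$ be the same collection for $\sigma_*|\tilde w|$ at $\tilde x_0$. By (\ref{eq.slow}),
\begin{equation}\label{eq.jets}
|\mathbf j|+|\mathbf j_0|\leq C\sigma_*,\qquad|\mathbf j-\mathbf j_0|\leq\big(C\kappa+O(s)\big)\sigma_*,
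\end{equation}
with $C$ universal.

Consider a point $\tilde y$, a number $0\leq s'\leq s$, and a real function $G(\tilde w)$ whose derivatives at $\tilde y$ are $\mathbf j'$. Let $\Phi(s',\tilde y,\mathbf j')$ be the Ricci form at $\tilde y$, for the density $m_{s'}$, of the level set of $q_{s'}-\tilde u+G$ through $\tilde y$. We keep $\tilde y$ and $\mathbf j'$ bounded, and require
$$
|\nabla G|\leq\sigma_1,\qquad G_{\tilde u\tilde u}+G_{\tilde v\tilde v}\geq0\qquad\text{at }\tilde y.
$$
This is a convex set of jets containing $0$, $\mathbf j$ and $\mathbf j_0$. On it, for small $s$, the space $\cH$ is a graph of bounded slope over the $\tilde z$-space, and the Levi form is at least $\frac12|d\tilde z|^2$. We may thus regard $\Phi$ as a Hermitian form in $d\tilde z$. By (\ref{eq.S}) it is a smooth function with bounded derivatives, and its restriction to $s'=0$ has universal bounds.

We noted after Lemma \ref{lem.model} that $\Phi(0,\tilde y,0)=0$ for all $\tilde y$. The bounds on the mixed second derivatives of $\Phi$, together with (\ref{eq.jets}), therefore give
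\begin{gather*}
\Phi(s,\tilde x,\mathbf j)=\Phi(s,\tilde x,0)+\Phi(0,\tilde x,\mathbf j)+O(s\sigma_*),\\
|\Phi(0,\tilde x,\mathbf j)-\Phi(0,\tilde x_0,\mathbf j_0)|\leq\big(C\kappa+O(s)\big)\sigma_* .
\end{gather*}
Now $\Phi(s,\tilde x,0)$ is the Ricci form of the level set of $\varphi$ through $x$. Since $|\varphi(x)|\leq\delta$, it is positive for small $\delta$ by (A2). By Lemma \ref{lem.model}(b), $\Phi(0,\tilde x_0,\mathbf j_0)\geq\frac12\sigma_*|d\tilde z|^2$. Hence the Ricci form of $\Sigma$ at $x$ satisfies
$$
\Phi(s,\tilde x,\mathbf j)\geq\Big(\frac12-C\kappa-O(\sqrt\delta)\Big)\sigma_*|d\tilde z|^2\geq\frac{\sigma_*}4|d\tilde z|^2
$$
for a small universal $\kappa$ and small $\delta$.

In the scalar version, apply the same argument to the trace of $\Phi$ with respect to the Levi form. It shows that this trace is at least $\sigma_*/4$.
\end{proof}

\vspace{0.2in}
\section{Energy Inequality}

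Throughout this section $\tau$ and $\kappa$ are fixed, $\cN=\cN(\delta/2)$, and $c,C$ denote positive universal constants.

\subsection{Test Functions}
Let $\chi_\lambda=\chi(|w|/\lambda-3)$. It equals $1$ for $|w|\leq4\lambda$ and $0$ for $|w|\geq5\lambda$. Near $\overline\cN$ we define two functions by
$$
\begin{array}{lll}
\beta=\lambda A(u/\lambda),&\psi=0&\text{if }w\in\lambda\Pi,\\[4pt]
\beta=\chi_\lambda u+(1-\chi_\lambda)|w|,\quad&\psi=-(1-\chi_\lambda)\Big(\log\dfrac{|w|}\lambda+\dfrac{u}{4|w|}\Big)\quad&\text{if }w\notin\lambda\Pi .
\end{array}
$$
On $\Sigma$ the two regions meet only where $u=3\lambda$, and near that set both definitions give $\beta=u$ and $\psi=0$. So $\beta>0$ and $\psi$ are smooth. Put $\hat\theta=\beta^{-1}\theta_\rho$.

Let $x\in\cN$, and consider the rescaled chart from the proof of Proposition \ref{prop.curv}. In each of the three cases $\tilde\rho$ is an explicit function with universal bounds, plus an error that is as small as we please once $\delta,\lambda,\eta$ are small. Hence the following hold on a ball of universal radius about $\tilde x$.
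\begin{itemize}
\item[(i)] The functions $\tilde\rho$, $\log(\beta/s^2)$, $\psi-\psi(x)$ and $\log m-\log m(x)$ have $C^{10}$ norm at most $C$.
\item[(ii)] Along $\Sigma$, $|d\tilde\rho|$ and the Levi form of $\tilde\rho$ are bounded below by $c$.
\end{itemize}
Since $\hat\theta=(s^2/\beta)\theta_{\tilde\rho}$, the form $\hat\theta$ has universally bounded geometry on $\cN$. In particular $|R_{\hat\theta}|\leq C$.

For a contact form $\theta=e^G\hat\theta$ put $\widehat R(\theta)=e^GR_\theta$. This is the trace of $\Ric_\theta$ with respect to the Levi form of $\hat\theta$. Set $\sigma_*=\sigma_1$ where $w\in\lambda\Pi$, and $\sigma_*=\sigma(|w|)$ elsewhere. The proof of Proposition \ref{prop.curv} shows that
\begin{equation}\label{eq.lower}
\widehat R(\theta_\mu)\geq c\,\sigma_*\quad\text{on }\cN .
\end{equation}
This bound degenerates where the bending begins. The function $\psi$ removes the degeneracy.

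\begin{lemma}\label{lem.test}
There is a universal $\alpha>0$ such that $\widehat R(e^{\alpha\psi}\theta_\mu)\geq c$ on $\cN$.
\end{lemma}

\begin{proof}
Write $\theta_\mu=e^G\hat\theta$, and take $\triangle_b$ and $|\partial_b\cdot|$ with respect to $\theta_\mu$. By (i) and (ii), $e^G|\triangle_b\psi|$ and $e^G|\partial_b\psi|^2$ are at most $C$. So (\ref{eq.scal}) and (\ref{eq.lower}) give
\begin{equation}\label{eq.alpha}
\widehat R(e^{\alpha\psi}\theta_\mu)\geq c\sigma_*+(n+1)\alpha\,e^G\triangle_b\psi-C\alpha^2 .
\end{equation}

We first compute the middle term in the flat model
$$
\rho=Q_k-u,\qquad m=1,\qquad\beta=|w|,\qquad\psi=-\log|w|-\frac{u}{4|w|}.
$$
Here $\theta_\mu$ is a constant multiple of $\theta_\rho$, and $N=-2\partial_u$. The fields $\partial_{z_j}+2(\partial_{z_j}Q_k)\partial_w$ form an $h$-orthonormal frame of $\cH$. By (\ref{eq.hess}),
$$
e^G\triangle_b\psi=|w|\big(-2|\partial Q_k|^2(\psi_{uu}+\psi_{vv})-2n\psi_u\big).
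$$
On the hypersurface, $\xi=u/|w|\in[0,1]$ and $|\partial Q_k|^2\leq2Q_k=2\xi|w|$. Also
$$
\psi_{uu}+\psi_{vv}=\frac{\xi}{4|w|^2},\qquad-|w|\psi_u=\xi+\frac{1-\xi^2}4 .
$$
Therefore $e^G\triangle_b\psi\geq-\xi^2+2n\xi+\frac n2(1-\xi^2)\geq\frac12$ in the model.

A point of $\cN$ with $\sigma_*<\sigma_1$ falls under Case 3 and has $|w|>5\lambda$. There the rescaled jets differ from those at a point of the model by at most $C\sigma_*+O(\sqrt\delta)$. Hence there is a universal $\sigma_0\in(0,\sigma_1)$ such that, for small $\delta$, we have $e^G\triangle_b\psi\geq\frac14$ wherever $\sigma_*\leq\sigma_0$. At these points the right side of (\ref{eq.alpha}) is at least $\alpha/2-C\alpha^2$. At all other points it is at least $c\sigma_0-C\alpha-C\alpha^2$. A small universal $\alpha$ makes both bounds positive.
\end{proof}

\begin{lemma}\label{lem.sob}
There is a universal $\Lambda_n>0$ such that, for all $U\in C_c^\infty(\cN)$,
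$$
\int U^2\,dV_{\hat\theta}\leq C\,\cE_{\hat\theta}(U),\qquad\Lambda_n\|U\|_p^2\leq\cE_{\hat\theta}(U).
$$
\end{lemma}

\begin{proof}
Write $\theta'=e^{\alpha\psi}\theta_\mu=e^{G'}\hat\theta$. By conformal invariance and Lemma \ref{lem.test},
$$
\cE_{\hat\theta}(U)=\cE_{\theta'}(e^{-nG'/2}U)\geq\int\widehat R(\theta')\,U^2\,dV_{\hat\theta}\geq c\int U^2\,dV_{\hat\theta}.
$$
This is the first inequality. Since $|R_{\hat\theta}|\leq C$, it implies
\begin{equation}\label{eq.h1}
\int\big(|\partial_bU|^2+U^2\big)dV_{\hat\theta}\leq C\,\cE_{\hat\theta}(U).
\end{equation}

By (i), (ii) and Moser's proof of the Darboux theorem, there is a universal $\varrho_0>0$ with the following property. Every Carnot--Carath\'eodory ball of $\hat\theta$ with radius $5\varrho_0$ and centre in $\cN$ embeds in the Heisenberg group by a contact map that distorts the Levi metric and the volume by at most a factor $C$.

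Take a maximal $\varrho_0$-separated set $\{x_j\}\subset\cN$. The balls $B(x_j,\varrho_0)$ cover $\cN$, and by comparing volumes the balls $B(x_j,2\varrho_0)$ overlap at most $C$ times. Let $\chi_j$ be cut-offs with $|\partial_b\chi_j|\leq C$, equal to $1$ on the smaller balls and supported in the larger ones. The Folland--Stein inequality $\|U\|_p^2\leq C\int|\partial_bU|^2$ on the Heisenberg group \cite{FS} gives
$$
\|U\|_p^2\leq\sum_j\|\chi_jU\|_p^2\leq C\sum_j\int|\partial_b(\chi_jU)|^2dV_{\hat\theta}\leq C\int\big(|\partial_bU|^2+U^2\big)dV_{\hat\theta}.
$$
Together with (\ref{eq.h1}), this proves the second inequality.
\end{proof}

\subsection{The Yamabe constant after surgery}
The number of handles is not bounded, so we cannot afford to lose a fixed factor at each of them. A logarithmic cut-off makes the loss arbitrarily small.

\begin{proposition}\label{prop.yam}
For every $\varepsilon>0$, the parameters can be chosen so that Propositions \ref{prop.family} and \ref{prop.curv} hold and
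$$
Y(\Sigma)\geq\min\{Y(M),\Lambda_n\}-\varepsilon .
$$
\end{proposition}

\begin{proof}
Fix $\delta$ small enough for all the preceding results. Let $T$ be large, put $\delta_1=e^{-T}\delta/8$, and take $5\lambda<\delta_1$. Choose a function $\omega:\Sigma\to[0,\pi/2]$ that vanishes on $\cN(\delta_1)$, equals $\pi/2$ outside $\cN(\delta/8)$, and in between is a fixed smooth function of $T^{-1}\log(|w|/\delta_1)$. In the charts of Case 3 we see that $|\partial_b\omega|_{\hat\theta}\leq C/T$.

Write $\cE=\cE_{\theta_\mu}$. For $U\in C^\infty(\Sigma)$ put $U_1=U\sin\omega$ and $U_2=U\cos\omega$. Then
$$
\cE(U_1)+\cE(U_2)=\cE(U)+2p\int|\partial_b\omega|^2U^2\,dV_{\theta_\mu} .
$$
The last integral has the same conformal invariance as $\cE$, so we may compute it with $\hat\theta$. Define $\chi_0\in C_c^\infty(\cN)$ to be $1$ where $w\in\lambda\Pi$ and $\chi(8|w|/\delta)$ elsewhere on $\cN$. It equals $1$ on $\cN(\delta/8)$. By the first inequality of Lemma \ref{lem.sob}, the integral is at most $CT^{-2}\cE(\chi_0U)$.

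We know that $R_{\theta_\mu}>0$ on $\Sigma$. By (\ref{eq.outer}) and (A2), $|\partial_b\chi_0|^2\leq C_\delta R_{\theta_\mu}$ for small $\lambda$. Here $C_\delta$ denotes a constant that may depend on $\delta$ and $(W,\varphi,\mu)$, but not on $T,\lambda,\eta$. Hence $\cE(\chi_0U)\leq C_\delta\cE(U)$, and
$$
\cE(U_1)+\cE(U_2)\leq(1+C_\delta T^{-2})\,\cE(U).
$$

By (\ref{eq.outer}), $U_1$ may be regarded as a function on $M_\lambda$. The function $U_2$ has compact support in $\cN$. Also
$$
\|U\|_p^2=\|U_1^2+U_2^2\|_{p/2}\leq\|U_1\|_p^2+\|U_2\|_p^2 .
$$
Lemma \ref{lem.sob} therefore gives
$$
Y(\Sigma)\geq\frac{\min\{Y(M_\lambda),\Lambda_n\}}{1+C_\delta T^{-2}} .
$$
Choose first $T$ large, then $\lambda$ small, and finally $\eta$ small. Since $Y(M_\lambda)\to Y(M)$, the result follows.
\end{proof}

\subsection{Proofs of the main results}\label{sec.end}
\

\textbf{Proof of Theorem \ref{thm.2}:} We may assume that the strictly plurisubharmonic function $\varphi$ on $W$ is Morse, with distinct critical values. We use induction on the number of critical points. A level set $M$ close to $M_-$ is positive and satisfies $Y(M)\geq Y(M_-)-\varepsilon/4$. If there is no critical point, take $M'=M$.

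Otherwise add a constant to $\varphi$ so that $M=\{\varphi=0\}$; if $M_-=\emptyset$, arrange that $\min\varphi>0$. Choose $a<0$ close to $0$, and $b$ slightly above the first critical value. By a $C^\infty$-small perturbation supported in $\mathring W$, we can make $\varphi$ real analytic near $\{a\leq\varphi\leq b\}$. This keeps the number of critical points and the positivity of $M$, and changes $Y(M)$ as little as we please. Now (A1) and (A2) hold on $\{a\leq\varphi\leq b\}$.

Propositions \ref{prop.family}, \ref{prop.curv}, \ref{prop.yam} and Lemma \ref{lem.collar} give a positive hypersurface $\Sigma'$ with
$$
Y(\Sigma')\geq\min\{Y(M_-),\Lambda_n\}-\varepsilon/2,
$$
together with a function $\varphi'$. Extend $\varphi'$ by $\varphi$ to the region $W'$ between $\Sigma'$ and $M_+$. Its level sets below $b$ are regular and strictly pseudoconvex, and it is strictly plurisubharmonic near $\{\varphi\geq b\}$. So $e^{C'\varphi'}$ is strictly plurisubharmonic for large $C'$. Thus $W'$ is a Stein cobordism from $\Sigma'$ to $M_+$ with one critical point fewer. Apply the induction hypothesis to $W'$ with $\varepsilon/2$. \qed

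\medskip
\textbf{Proof of Theorem \ref{thm.1}:} Since $X$ is Stein, $\Omega$ has a defining function that is strictly plurisubharmonic near $\overline\Omega$. So $\overline\Omega$ is a Stein cobordism with $M_-=\emptyset$. Apply the Ricci version of Theorem \ref{thm.2} with $\varepsilon=c_n=\Lambda_n/2$. \qed

\medskip
\textbf{Proof of Corollary \ref{cor.1}:} Part (a) follows from Theorem \ref{thm.1}, Gray's theorem, and the embedding of a Stein manifold in some $\C^N$.

For (b), Takeuchi \cite{Ta} proved that every closed embeddable strictly pseudoconvex CR three-manifold has nonnegative CR Paneitz operator. With (a), this gives one implication. Conversely, if $Y>0$ and the CR Paneitz operator is nonnegative, then the CR structure is embeddable by \cite{CCY}. It then bounds a strictly pseudoconvex complex surface, by \cite{HL} and resolution of singularities. By Bogomolov--de Oliveira \cite{BO}, the contact boundary of such a surface is Stein fillable; see also \cite[Chapter 5]{CE}. \qed

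\medskip
\textbf{Proof of Corollary \ref{cor.2}:} Part (a) is Theorem \ref{thm.1} for the Euclidean volume form, combined with Theorem \ref{thm.known}.

In (b) the condition is necessary, because a strictly plurisubharmonic Morse function has no critical point of index greater than $n+1$. Conversely, for $n\geq2$, Eliashberg's theorem \cite{El} \cite[Chapter 8]{CE} says that a domain with such a handle decomposition is isotopic to a strictly pseudoconvex one. Now apply (a). \qed

\end{document}
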